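\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Many cosets and the twelfth moment]{The second moment of Dirichlet $L$-functions along many cosets and the twelfth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the twelfth moment of the Dirichlet $L$-functions modulo $q$ up to height $T$ by $(qT)^{2+\eps}$, for every modulus $q$ and every $T\geq q^{1/2}$. The same exponent holds at the central point whenever $q$ has a sufficiently smooth divisor of size $q^{1/3}$, the rest of $q$ being arbitrary. Both results come from a bound for the second moment over any union of cosets and short intervals, which holds with no restrictions on the modulus.
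\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Weyl bound and the twelfth moment}
Petrow and Young \cite[Thm.\ 1.1]{PY} proved that every primitive character $\chi$ modulo $q$ satisfies
\begin{equation}\label{eq:Weyl}
L(1/2+it,\chi)\ll (q(1+|t|))^{1/6+\eps}.
\end{equation}
More is known for the zeta function. By a theorem of Heath-Brown \cite{HB12}, the whole twelfth moment up to height $T$ is no larger than what the Weyl bound allows for a single value. We prove the corresponding statement for the family of all characters to an arbitrary modulus.

\begin{mytheo}\label{thm:hybrid}
For all $q\geq1$, $T\geq q^{1/2}$ and $\eps>0$ we have
\begin{equation}\label{eq:hybrid}
\sum_{\chi\bmod q}\int_{-T}^{T}|L(1/2+it,\chi)|^{12}\,dt\ll_\eps (qT)^{2+\eps}.
\end{equation}
\end{mytheo}

Divisors of $q$ can take the place of the height. From now on $T\geq1$ and $Q=qT$. Let $\Delta=\Delta(q,T)$ be the least number such that, for each $Y\in[1,Q^{1/3}]$, there are $d\mid q$ and a real $G\in[1,T]$ with
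\[
Y/\Delta\leq dG\leq Y.
\]
A set $\cR$ of pairs $(\chi,t)$, with $\chi$ modulo $q$ and $|t|\leq T$, is \emph{well-spaced} if $|t-t'|\geq1$ for distinct pairs $(\chi,t),(\chi,t')\in\cR$.

\begin{mytheo}\label{thm:general}
For all $q,T\geq1$ and every well-spaced set $\cR$ we have
\[
\sum_{(\chi,t)\in\cR}|L(1/2+it,\chi)|^{12}\ll_\eps\Delta\, Q^{2+\eps}.
\]
\end{mytheo}

If $T\geq q^{1/2}$, then $T\geq Q^{1/3}$ and $\Delta=1$. Theorem \ref{thm:hybrid} follows on taking the maximum of the integrand over each unit interval. Next suppose that $s\mid q$ has no prime factor above $y$. Choosing for $d$ the largest divisor of $s$ not exceeding $Y$ shows that $\Delta\leq\max(1,\,y/T,\,Q^{1/3}/(sT))$.

\begin{mycoro}\label{cor:smooth}
If $q$ has a divisor $s\geq q^{1/3}$ with no prime factor above $y$, where $y\geq1$, then
\[
\sum_{\chi\bmod q}|L(1/2,\chi)|^{12}\ll_\eps y\,q^{2+\eps}.
\]
\end{mycoro}

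Up to factors $Q^\eps$, the left hand side of \eqref{eq:hybrid} was bounded by $q^3T^2$ by Meurman \cite{Meurman}, and \eqref{eq:Weyl} together with the fourth moment gives $Q^{7/3}$. At $T=q^2$, for instance, both give $q^7$, while Theorem \ref{thm:hybrid} gives $q^6$. Motohashi \cite{Motohashi} studied the twelfth moment of a single $L$-function of prime conductor in the range $T\geq q^{1/2}$. Jutila and Motohashi \cite{JM} treated the moment with a further average over $q$.

At the central point, Nunes \cite{Nunes} obtained the exponent $2$ for smooth square-free $q$, and Mili\'cevi\'c and White \cite{MW} obtained $p^Aq^{2+\eps}$ for powers of an odd prime $p$. Corollary \ref{cor:smooth} contains both bounds, with $A=1$, and allows $q$ to have an arbitrary factor of size $q^{2/3}$. Mili\'cevi\'c and White asked for a unified theorem covering moduli with a few well-placed factors, or a hybrid moment, and they named degenerate critical points as the likely difficulty. Theorem \ref{thm:general} is such a theorem.

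Two limitations should be stated. For $q$ prime and $T=1$ we have $\Delta=q^{1/3}$, and we gain nothing over \eqref{eq:Weyl}. Thus the bound $q^{2+\eps}$ for prime moduli is \emph{not} proved here. Also, exponents slightly below $2$ are now known for the zeta function, by de Faveri and Pandey \cite{dFP}, and for powers of a fixed odd prime, by Miao and Zhang \cite{MZ}. We do not improve on those two cases.

\subsection{The second moment problem along many cosets}
Let $d\mid q$, $1\leq G\leq T$ and $D=dG$. A \emph{window} is a set of the form
\[
\{(\chi\psi,t):\ \psi\bmod d,\ \ t_0\leq t\leq t_0+G\}.
\]
This is a close-knit family in the language of \cite[\S1.5]{PY}. The fourth moment bound of \cite{PY} concerns one coset, and its authors ask for $q$-aspect versions of the further estimates of Iwaniec \cite{Iwaniec}, which treat many short intervals at once. We prove a many-window estimate for the second moment.

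\begin{mytheo}\label{thm:windows}
Let $\cR$ be a well-spaced set whose characters are primitive modulo $q$. If $\cR$ is covered by $R$ windows, then
\begin{equation}\label{eq:windows}
\sum_{(\chi,t)\in\cR}|L(1/2+it,\chi)|^2\ll_\eps Q^\eps\mathcal B,\qquad
\mathcal B:=RD+R(QD)^{1/4}+(RQ/D)^{1/2}.
\end{equation}
\end{mytheo}

Bounds of this kind for one window are implicit in \cite{HBhybrid}; see \cite{Young}. The route from short second moments to the twelfth moment is that of \cite{HB12}, as adapted to the $q$-aspect in \cite{Nunes,MW}. The new input, which lets us follow it for all $q$, $d$ and $T$, is the next theorem.

\subsection{A correlation sum with characters}
Suppose that $c\mid q$ and that every prime factor of $q$ divides $q_0=q/c$. For $\chi$ modulo $q$ put
\[
\Phi_\chi(x)=\chi(x+c)\overline{\chi}(x).
\]
This is $\chi(1+c\overline x)$ if $(x,q)=1$ and zero otherwise, so it has period $q_0$. For $\Omega\subseteq\Z/q_0\Z$ define
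\[
C_\Omega(\chi,\chi';b)=\sum_{\substack{x\bmod q_0\\ x,\ x+b\in\Omega}}\Phi_\chi(x)\overline{\Phi_{\chi'}(x+b)}.
\]

\begin{mytheo}\label{thm:correlation}
There is a partition of $\Z/q_0\Z$ into $O_\eps(q_0^\eps)$ sets $\Omega$, depending only on $q$ and $c$, such that
\[
C_\Omega(\chi,\chi';b)\ll_\eps q_0^{1/2+\eps}\,(b,q_0)
\]
for each part $\Omega$, all primitive $\chi,\chi'$ modulo $q$, and all $b\in\Z$.
\end{mytheo}

\subsection{A sketch}
This subsection is informal and is not used later. Take $q=p^3$ and $d=1$. After Poisson summation, the off-diagonal part of the second moment over a window is a sum of length $Q/G^2$. Its terms are the Fourier coefficients of $\Phi_\chi$ (with $c=1$), times an archimedean factor, times divisor-like weights that do not depend on the window. Cauchy's inequality removes the weights, and leaves the correlations of $\Phi_\chi$ and $\Phi_{\chi'}$ at shifts $|b|\ll G$. Square-root cancellation in these gives \eqref{eq:windows}.

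However, the complete correlation can be as large as $p^2=p^{1/2}q^{1/2}$, when two critical points merge. This resembles the singular characters of \cite{PY}. The exceptional pairs $(\chi,\chi')$ are rare, but the windows are given to us and may consist of such pairs. Nor does the average over $b$ help when $G$ is small.

Write $\zeta=1+c/x$ and $\zeta'=1+c/(x+b)$. It turns out that a critical point is degenerate only if $\zeta\zeta'\equiv-1$, a condition in which \emph{the characters do not appear}. So before using Cauchy's inequality we cut $\Phi_\chi$ into pieces, in such a way that $\zeta$ and $-1/\zeta$ lie in different pieces. Only a piece and its own translates are then ever correlated. Near the fixed points $\zeta^2=-1$ the cutting has to be repeated at every $p$-adic scale.

\subsection{Bounds on character sums}
The argument does not depend on where the interval of summation begins.

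\begin{mytheo}\label{thm:charsums}
For all integers $q>1$, $N\geq1$ and $a$ we have
\[
\sum_{\substack{\chi\bmod q\\ \mathrm{primitive}}}\Big|\sum_{a<n\leq a+N}\chi(n)\Big|^{12}\ll_\eps\Delta(q,1)^3N^6q^{2+\eps}.
\]
\end{mytheo}

\subsection{Organization of the paper}
Sections \ref{sec:padic} and \ref{sec:C} are local, and prove Theorem \ref{thm:correlation}. Section \ref{sec:reduction} reduces the other theorems to Proposition \ref{prop:main}, on Dirichlet polynomials. Section \ref{sec:sieve} turns Theorem \ref{thm:correlation} into a large sieve inequality, and Section \ref{sec:harmonic} proves the proposition.

\subsection{Notation}
\begin{itemize}
\item Implied constants may depend on $\eps$, whose value may change between occurrences unless it has been fixed.
\item We write $e(x)=e^{2\pi ix}$, $e_q(x)=e(x/q)$ and $\widehat f(\xi)=\int_\R f(y)e(-y\xi)\,dy$. The divisor function is $\tau$.
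\item On $\Q_p$, the valuation is $v$, the ring $\Z_p$ has measure $1$, and $e$ is the character trivial on $\Z_p$ that agrees with $e^{2\pi ix}$ on $\Z[1/p]$.
\item A character is said to be modulo $d$ if its conductor divides $d$.
\item $W\geq0$ is a fixed smooth function supported on $[1/2,2]$, with $\sum_{j\in\Z}W(x/2^j)=1$ for $x>0$.
\end{itemize}

\section{Character sums to prime power modulus}\label{sec:padic}
\subsection{The Postnikov formula}
Let $\chi$ be primitive modulo $p^\beta$, where $\beta\geq2$, and $\beta\geq3$ if $p=2$. Then there is $\ell\in\Z_p^\times$ with
\begin{equation}\label{eq:Postnikov}
\chi(u)=e(\ell p^{-\beta}\log_p u)\qquad(u\in1+2p\Z_p).
\end{equation}
A proof is given in \cite[\S2]{PY}.

\subsection{Stationary phase}
Call a power series \emph{integral} if its coefficients lie in $\Z_p$ and tend to $0$. If $h$ is integral, then $t\mapsto t+ph(t)$ is an isometry of $\Z_p$, hence a measure-preserving bijection. The following lemma is standard.

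\begin{mylemma}\label{lem:phase}
Let $f(t)=\sum_{n\geq1}a_nt^n$ with $a_n\in\Q_p$ tending to $0$, and let $J=\int_{\Z_p}e(f(t))\,dt$.
\begin{enumerate}
\item If $v(a_1)<0$ and $v(a_n)>v(a_1)$ for all $n\geq2$, then $J=0$.
\item If $a_1=0$, $a_2\neq0$ and $a_n\in4pa_2\Z_p$ for all $n\geq3$, then $|J|\leq2p^{v(a_2)/2}$.
\end{enumerate}
\end{mylemma}
\begin{proof}
In (1) we have $f=a_1(t+ph)$ with $h$ integral, so $J=\int e(a_1t)\,dt=0$. In (2) we have $f=a_2t^2(1+4ph)$. Since $(1+4x)^{1/2}\in1+x\Z[[x]]$, this equals $a_2(t+ph_1)^2$ with $h_1$ integral. Hence $J=\int e(a_2t^2)\,dt$, a normalized quadratic Gauss sum.
\end{proof}

\section{The behavior of $C_\Omega(\chi,\chi';b)$}\label{sec:C}
By the Chinese remainder theorem, and since $\prod_{p^\gamma\|q_0}O(\gamma)\ll q_0^\eps$, Theorem \ref{thm:correlation} follows by taking products of the partitions in the next statement.

\begin{myprop}\label{prop:local}
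Let $p$ be prime, let $c\in\Z$, and suppose $\gamma:=\beta-v(c)\geq1$. There is a partition of $\Z/p^\gamma\Z$ into $O(\gamma)$ sets $\Omega$ such that, for all primitive $\chi,\chi'$ modulo $p^\beta$ and all $b$,
\begin{equation}\label{eq:local}
C:=\sum_{\substack{x\bmod p^\gamma\\ x,\ x+b\in\Omega}}\Phi_\chi(x)\overline{\Phi_{\chi'}(x+b)}\ll p^{\gamma/2}(b,p^\gamma).
\end{equation}
The implied constants are absolute.
\end{myprop}

Put $j=v(b)$. The bound is trivial unless $j<\gamma/2$, which we assume throughout this section.

\subsection{The phase}
Define
\begin{gather*}
P(x)=x(x+c),\qquad\zeta(x)=1+c/x,\\
E(x)=x(x+b)+(x+c)(x+b+c)=x(x+b)\big(1+\zeta(x)\zeta(x+b)\big).
\end{gather*}
Only those $x$ for which $P(x)P(x+b)$ is a unit contribute to $C$. Suppose that \eqref{eq:Postnikov} is available, with parameters $\ell,\ell'$ for $\chi,\chi'$, and set
\[
\phi(x)=\frac{\ell'}{P(x+b)}-\frac{\ell}{P(x)}=\frac{\ell'-\ell}{P(x+b)}-\frac{\ell b(2x+b+c)}{P(x)P(x+b)}.
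\]
A direct calculation gives
\begin{equation}\label{eq:key}
\frac{d}{dx}\big(P(x+b)\phi(x)\big)=\frac{\ell\,b\,E(x)}{P(x)^2}.
\end{equation}

Let $P(x_0)P(x_0+b)$ be a unit, and expand $\phi(x_0+y)=\sum_{n\geq0}\phi_ny^n$. With $\mu=\min(j,v(\ell-\ell'))$, the second formula for $\phi$ shows that
\begin{equation}\label{eq:coeffs}
v(\phi_n)\geq\mu\ \text{ for all }n,\qquad v(\phi_0)=\mu\ \text{ if }\mu<j.
\end{equation}
From \eqref{eq:key} we obtain
\begin{equation}\label{eq:phi1}
\begin{gathered}
v(\phi_1)\geq\min\big(v(\phi_0),\,j+v(E(x_0))\big),\\
v(\phi_1)=j+v(E(x_0))\quad\text{if }v(\phi_0)>j+v(E(x_0)).
\end{gathered}
\end{equation}

Now let $x=x_0+p^kt$ with $t\in\Z_p$ and $k\geq v(2p)$. Since $\zeta'/\zeta=-c/P$, formula \eqref{eq:Postnikov} shows that $\Phi_\chi(x)\overline{\Phi_{\chi'}(x+b)}$ is a constant of modulus one times $e(f(t))$, where $f(0)=0$ and $f'(t)=cp^{k-\beta}\phi(x)$. The coefficients of $f=\sum a_nt^n$ therefore satisfy
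\begin{equation}\label{eq:an}
v(a_{n+1})=k(n+1)+v(\phi_n)-v(n+1)-\gamma\qquad(n\geq0).
\end{equation}

\subsection{Sets on which $E$ has constant size}
Let $\kappa=0$ if $p\geq5$, and $\kappa=3$ if $p\leq3$.

\begin{mylemma}\label{lem:constantE}
Let $i\geq0$ and $\alpha=i+1+\kappa$. Let $\mathcal X\subseteq\Z_p$ be a union of classes modulo $p^\alpha$ on which $P(x)P(x+b)$ is a unit and $v(E(x))=i$. If
\begin{equation}\label{eq:room}
\gamma\geq3i+j+2+3\kappa,
\end{equation}
then
\[
p^\gamma\Big|\int_{\mathcal X}\Phi_\chi(x)\overline{\Phi_{\chi'}(x+b)}\,dx\Big|\leq4p^{(\gamma+i+j)/2}.
\]
\end{mylemma}
\begin{proof}
Condition \eqref{eq:room} makes \eqref{eq:Postnikov} available. Call a class modulo $p^\alpha$ in $\mathcal X$ \emph{stationary} if $v(\phi)\geq i+j+\alpha$ at one of its points.

Split a non-stationary class into classes modulo $p^k$, with $k=\alpha+\kappa$. Let $x_0$ lie in one of them, and put $\nu=v(\phi_0)\leq i+j+\alpha-1$. By \eqref{eq:phi1} and \eqref{eq:coeffs},
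\[
v(\phi_1)\geq\nu-\alpha+1,\qquad v(\phi_n)\geq\nu-i-\alpha+1\geq\nu-2\alpha+2.
\]
So \eqref{eq:an} gives
\[
v(a_2)-v(a_1)\geq\kappa+1-v(2)>0,\qquad v(a_{n+1})-v(a_1)\geq n-v(n+1)>0\quad(n\geq2).
\]
Also $v(a_1)=k+\nu-\gamma<0$ by \eqref{eq:room}. By Lemma \ref{lem:phase}(1), the non-stationary classes contribute nothing.

Next let $v(\phi(x_0))\geq i+j+\alpha$. Then $\mu=j$ and $v(\phi_1)=i+j$. As $\alpha>i$, we may write
\[
\phi(x_0+p^\alpha t)=\phi_0+\phi_1p^\alpha(t+ph(t))
\]
with $h$ integral, so $\phi$ has a zero in the class of $x_0$. The zeros of $\phi$ are roots of a non-zero polynomial of degree at most two. Hence there are at most two stationary classes.

In such a class, take $x_0$ to be the zero, and take $k=\alpha$. Then $a_1=0$ and again $v(\phi_1)=i+j$, so $v(a_2)\leq2\alpha+i+j-\gamma$. For $n\geq2$,
\[
v(a_{n+1})-v(a_2)\geq\alpha(n-1)-i-v(n+1)\geq(1+\kappa)(n-1)-v(n+1)\geq v(4p).
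\]
By Lemma \ref{lem:phase}(2), the integral over the class is at most $2p^{-\alpha}p^{v(a_2)/2}\leq2p^{(i+j-\gamma)/2}$ in absolute value.
\end{proof}

\subsection{Cases needing no partition}
In this subsection $\Omega=\Z/p^\gamma\Z$.

First let $\gamma=1$, so that $p\nmid b$. We may assume $p$ is odd. If $p\nmid c$, the sets $\{0,-c\}$ and $\{-b,-b-c\}$ differ modulo $p$. If $p\mid c$, then $\Phi_\chi(x)=e_p(a\overline x)$ and $\Phi_{\chi'}(x)=e_p(a'\overline x)$ with $p\nmid aa'$, and $a/x-a'/(x+b)$ has a simple pole. In both cases Weil's bound gives $C\ll p^{1/2}$.

Now let $\gamma\geq2$, and suppose that $p\mid c$ or $p\leq3$. Let $\mathcal X$ be the set where $P(x)P(x+b)$ is a unit. Then $v(E)=v(2)$ on $\mathcal X$:
\begin{itemize}
\item if $p$ is odd and $p\mid c$, then $\zeta(x)\equiv\zeta(x+b)\equiv1\pmod p$;
\item if $p=3$ and $3\nmid c$, then $\zeta(x)\equiv\zeta(x+b)\equiv2\pmod3$;
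\item if $p=2$, then $\mathcal X$ is empty unless $b$ and $c$ are even, and in that case $E=2x(x+b)+c(2x+b)+c^2\equiv2\pmod4$.
\end{itemize}
Lemma \ref{lem:constantE} with $i=v(2)$ gives \eqref{eq:local} whenever \eqref{eq:room} holds. For $p\geq5$ it does hold, because $j<\gamma/2$. For $p\leq3$ it can fail only if $\gamma<28$, and then $C\ll1$.

\subsection{The partition}
There remains the case $p\geq5$, $p\nmid c$, $\gamma\geq2$. Here $x\mapsto\zeta(x)$ preserves distances between units. Put $I=\lceil(\gamma-1)/4\rceil\geq1$. The $x$ with $p\mid P(x)$ form one part, which contributes nothing. We sort the other $x$ by the value of $\zeta=\zeta(x)$. Below, $\iota$ runs over the square roots of $-1$ in $\Z_p$, if there are any.
\begin{itemize}
\item \emph{Level $0$.} Divide the residues $\zeta\in\mathbb F_p^\times$ with $\zeta^2\neq-1$ into two sets, so that $\zeta$ and $-1/\zeta$ are never in the same set. This gives two parts.
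\item \emph{Level $i$, for $1\leq i<I$.} For each $\iota$ and each sign, take the $\zeta=\iota(1+p^iu)$ with $\pm u\bmod p\in\{1,\dots,(p-1)/2\}$.
\item \emph{Level $I$.} For each $\iota$, take the $\zeta\equiv\iota\pmod{p^I}$.
\end{itemize}
There are $O(\gamma)$ parts. Let $\Omega$ have level $i$. It lies in one class modulo $p^i$, so we may assume $j\geq i$. The trivial bound $|C|\leq p^{\gamma-i}$ then proves \eqref{eq:local} unless
\begin{equation}\label{eq:nontrivial}
\gamma\geq2i+2j+1,
\end{equation}
which we assume as well.

Suppose $i<I$. Then $\Omega$ is a union of classes modulo $p^{i+1}$, and $v(E(x))=i$ whenever $x,x+b\in\Omega$. For $i=0$ this is the defining property. For $i\geq1$ it holds because
\[
1+\iota^2(1+p^iu)(1+p^iu')=-p^i(u+u'+p^iuu')
\]
and $p\nmid u+u'$. If $j>i$, then \eqref{eq:room} follows from \eqref{eq:nontrivial}. If $j=i$, it follows from $i<(\gamma-1)/4$. Lemma \ref{lem:constantE} now gives $|C|\leq4p^{(\gamma+i+j)/2}\leq4p^{\gamma/2+j}$.

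Suppose finally that $i=I$. Since $\gamma\leq4I+1$, condition \eqref{eq:nontrivial} forces $j=I$ and $\gamma=4I+1$. The sum runs over a whole class $x_0+p^I\Z_p$, on which $v(E)\geq I$. Thus $|C|=p^{\gamma-I}|\int e(f(t))\,dt|$, where $f$ satisfies \eqref{eq:an} with $k=I$. If $\mu<j$, the integral vanishes by \eqref{eq:coeffs} and Lemma \ref{lem:phase}(1). If $\mu=j$, then with $\nu=v(\phi_0)$ we have
\begin{gather*}
v(a_1)=\nu-3I-1,\qquad v(a_2)\geq\min(\nu,2I)-2I-1,\\
v(a_3)\geq-1,\qquad v(a_n)\geq0\quad(n\geq4).
\end{gather*}
For $\nu<3I$ the integral again vanishes by Lemma \ref{lem:phase}(1).

For $\nu\geq3I$, both $\phi_0$ and $\phi_1$ are divisible by $p^{2I}$. Moreover
\[
E'(x_0)=2(2x_0+b+c)\equiv2x_0(1+\iota)\pmod p
\]
is a unit, while $p\mid E(x_0)$. Differentiating \eqref{eq:key} therefore shows that $v(\phi_2)=I$, that is, $v(a_3)=-1$. So $pf$ reduces modulo $p$ to a polynomial of degree exactly three. Weil's bound gives $|C|\leq2p^{\gamma-I-1/2}=2p^{\gamma/2+j}$. This completes the proof of Proposition \ref{prop:local}. \qed

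\section{Reduction to Dirichlet polynomials}\label{sec:reduction}
For $a\in\Z$ and $N\geq1$ let
\[
S_N(\chi,t)=\sum_{n\geq1}\frac{\chi(n+a)}{n^{1/2+it}}W\Big(\frac nN\Big).
\]
Call pairs $(\chi_r,t_r)$, $1\leq r\leq R$, \emph{separated} if the $\chi_r$ are primitive modulo $q$, if $|t_r|\leq T$, and if $|t_r-t_{r'}|\geq G$ whenever $r\neq r'$ and $\chi_r\overline{\chi_{r'}}$ is a character modulo $d$.

\begin{myprop}\label{prop:main}
For separated pairs and $1\leq N\leq Q$ we have, uniformly in $a$,
\[
\sum_{r\leq R}\ \sum_{\psi\bmod d}\int_{t_r}^{t_r+G}|S_N(\chi_r\psi,t)|^2\,dt\ll Q^\eps\Big(\mathcal B+\sum_{r\leq R}\frac{DN}{q(G+|t_r|)}\Big).
\]
\end{myprop}

We assume this for the rest of the section.

\begin{proof}[Proof of Theorem \ref{thm:windows}]
Take $a=0$. In the approximate functional equation \cite[Thm.\ 5.3, Prop.\ 5.4]{IK}, insert the partition of unity $W(n/N)$. The terms with $N>q(|t|+3)$ contribute $O(1)$, as does the polar term when $q=1$. In the others, remove the remaining smooth weight by Mellin inversion. Cauchy's inequality gives, for $\chi$ primitive and $|t|\leq T$,
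\begin{equation}\label{eq:AFE}
|L(1/2+it,\chi)|^2\ll1+Q^\eps\sum_{\substack{1\leq N\leq q(|t|+3)\\ N\text{ dyadic}}}\int_\R\frac{|S_N(\chi,t')|^2}{(1+|t'-t|)^{10}}\,dt'.
\end{equation}
The term $1$ contributes $|\cR|\ll RD$.

At the cost of doubling $R$, we may suppose that the windows are distinct, that each meets $\cR$, and that they start at points $t_r\in G\Z$. Then $|t_r|\leq2T$, and each coset has a primitive representative $\chi_r$. For a given $N\leq4Q$, only the $r$ with $N\leq4q(G+|t_r|)$ occur. If $t'\in[t_r+jG,t_r+(j+1)G]$, then the sum of $(1+|t'-t|)^{-10}$ over $1$-spaced points $t\in[t_r,t_r+G]$ is $O((1+|j|)^{-8})$.

Apply Proposition \ref{prop:main} to the pairs $(\chi_r,t_r+jG)$, with $(|j|+4)T$ in place of $T$. Since $N\leq4(1+|j|)q(G+|t_r+jG|)$, the result is $O((1+|j|)^2Q^\eps\mathcal B)$. Summing over $j$ and $N$ proves \eqref{eq:windows}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
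If $\chi$ is induced by $\chi^*$ modulo $q^*$, then $|L(1/2+it,\chi)|\leq\tau(q)|L(1/2+it,\chi^*)|$. Also $\Delta(q^*,T)\leq(q/q^*)\Delta(q,T)$, because $(d,q^*)\geq dq^*/q$ for $d\mid q$. So we may assume that all characters are primitive.

Fix $\eps>0$ and let $Q$ be large. Values at most $1$ contribute $O(Q)$. By a dyadic decomposition, it suffices to bound $RV^{12}$, where $V\geq1$ and $R$ counts the pairs in $\cR$ with $V<|L(1/2+it,\chi)|\leq2V$.

The discrete fourth moment bound \cite[Ch.\ 10]{Montgomery} gives $RV^4\ll Q^{1+\eps}$. This is enough if $V^8\leq Q^{1+8\eps}$. Otherwise put
\[
Y=\min(V^8Q^{-1-8\eps},\,Q^{1/3})\geq1,
\]
and choose $D=dG\in[Y/\Delta,Y]$. Then
\[
D\leq(QD)^{1/4}\leq V^2Q^{-2\eps}.
\]
Cover each of the $R$ pairs by its own window. The left side of \eqref{eq:windows} is at least $RV^2$, and it absorbs the first two terms of $\mathcal B$. Hence $RV^4\ll Q^{1+2\eps}/D$, and
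\begin{equation}\label{eq:last}
RV^{12}\ll\Delta Q^{1+2\eps}\,V^8/Y.
\end{equation}
If $R\neq0$, then $V\ll Q^{1/6+\eps}$ by \eqref{eq:Weyl}, so $V^8/Y\ll Q^{1+8\eps}$.
\end{proof}

When $\Delta=1$, the bound $V\ll Q^{1/6+\eps}$ is the case $R=1$, $D=Q^{1/3}$ of Theorem \ref{thm:windows}. Thus Theorem \ref{thm:hybrid} does not depend on \eqref{eq:Weyl}.

\begin{proof}[Proof of Theorem \ref{thm:charsums}]
By periodicity we may assume $N\leq q$. Take $T=1$, and let $Z(\chi)=N^{-1/2}\sum_{a<n\leq a+N}\chi(n)$. Choose a smooth $\rho$ with $\rho(x)+\rho(1-x)=1$ and $\rho(x)=0$ for $x\geq2/3$. Then
\[
N^{1/2}Z(\chi)=\sum_{n\geq1}\big(\chi(n+a)+\chi(-1)\chi(n-a-N-1)\big)\rho\Big(\frac n{N+1}\Big).
\]
A dyadic partition and Mellin inversion show that $|Z(\chi)|^2$ obeys \eqref{eq:AFE} with $t=0$, summed over the two shifts $a$ and $-a-N-1$. So \eqref{eq:windows} holds with $Z(\chi)$ in place of $L(1/2,\chi)$.

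Taking $R=1$ and $D\in[q^{1/3}/\Delta,q^{1/3}]$ gives $|Z(\chi)|^2\ll\Delta^{1/2}q^{1/3+\eps}$. Cochrane and Shi \cite{CS} proved that $\sum_{\chi\neq\chi_0}|Z(\chi)|^4\ll q^{1+\eps}$. We may therefore repeat the previous proof, now with $V^8/Y\ll\Delta^2q^{1+8\eps}$ in \eqref{eq:last}.
\end{proof}

\section{A large sieve inequality}\label{sec:sieve}
\subsection{The archimedean correlation}
Let $X\geq G$ and $\delta=1/X$. Let $w$ be smooth and supported on $[1/2,2]$, with $w^{(j)}\ll_j1$. Put
\begin{equation}\label{eq:ft}
f_t(y)=w(y)(1+\delta/y)^{-it},\qquad A_{t,t'}(z)=\int_\R f_t(y)\overline{f_{t'}(y+z)}\,dy.
\end{equation}
The phase of $f_t$ has derivative $t\delta/P(y)$, where now $P(y)=y(y+\delta)$. Integration by parts gives, for every $B>0$,
\begin{equation}\label{eq:ibp}
\begin{gathered}
\widehat{f_t}(\xi)\ll_B\Big(1+\frac{|\xi|}{1+|t|/X}\Big)^{-B},\qquad\widehat{f_t}(0)\ll\Big(1+\frac{|t|}X\Big)^{-1},\\
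A_{t,t'}(0)\ll\Big(1+\frac{|t-t'|}X\Big)^{-2}.
\end{gathered}
\end{equation}
The real analogue of $E$ is positive, so no partition is needed at this place.

\begin{mylemma}\label{lem:arch}
We have $A_{t,t'}(z)=0$ for $|z|\geq2$. If $1\leq U\leq1+|t|/X$, then $A_{t,t'}(z)\ll(1+U|z|)^{-1/2}$, uniformly in $t'$.
\end{mylemma}
\begin{proof}
The integral is over the interval where $y$ and $y+z$ both lie in $[1/2,2]$, which gives the first claim. Let $H=|tz|\delta$. Since $1+U|z|\leq3(1+H)$, it suffices to prove the bound $H^{-1/2}$ when $H\geq1$.

The derivative of the phase is $F(y)/P(y+z)$, where $F(y)=t\delta P(y+z)/P(y)-t'\delta$. As in \eqref{eq:key},
\[
F'(y)=-t\delta z\,\frac{y(y+z)+(y+\delta)(y+z+\delta)}{P(y)^2}.
\]
So $F$ is monotonic and $|F'|\asymp H$. The set where $|F|\leq H^{1/2}$ is thus an interval of length $O(H^{-1/2})$. On each of the at most two remaining intervals $1/F$ is monotonic, and one integration by parts gives $O(H^{-1/2})$.
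\end{proof}

\subsection{The inequality}\label{sec:ineq}
Let $d\mid g\mid q$. As in \cite[\S8]{PY}, write $q=q_1q_2$, where $q_1$ is the product of the prime powers $p^\beta\|q$ that divide $g$. Put
\[
c=g/q_1,\qquad q_0=q/g=q_2/c,\qquad\lambda=\frac D{gX}\leq1.
\]
Then $(q_1,q_2)=1$, and every prime factor of $q_2$ divides $q_0$. Given separated pairs $(\chi_r,t_r)$, let $\chi_{r,2}$ be the component of $\chi_r$ modulo $q_2$, and set
\[
\Phi_r(x)=\chi_{r,2}(x+c)\overline{\chi_{r,2}}(x),\qquad K_r(m)=\sum_{x\bmod q_0}\Phi_r(x)e_{q_0}(mx).
\]

\begin{mylemma}\label{lem:sieve}
Let $\theta>0$, $(l,q_0)=1$ and $|\xi_r|\leq1$. Suppose $1\leq U\leq1+|t_r|/X$ for all $r$. Then
\[
\sum_{m\in\Z}\Big|\sum_{r\leq R}\xi_rK_r(lm)\widehat{f_{t_r}}(\theta m)\Big|^2\ll q^\eps\Big(\frac{Rq_0}{\lambda\theta}+\frac{R^2q_0^{3/2}}{U^{1/2}}\Big).
\]
\end{mylemma}
\begin{proof}
Use the partition of Theorem \ref{thm:correlation} for the modulus $q_2$. By Cauchy's inequality, at the cost of a factor $q^\eps$ we may restrict $x$ in the definition of $K_r$ to one part $\Omega$, the same for all $r$. Write $C_{r,r'}(b)=C_\Omega(\chi_{r,2},\chi_{r',2};b)$. After this restriction,
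\begin{align*}
K_r(lm)\overline{K_{r'}(lm)}&=\sum_{b\bmod q_0}C_{r,r'}(b)e_{q_0}(-lbm),\\
\widehat{f_t}(\xi)\overline{\widehat{f_{t'}}(\xi)}&=\int_\R A_{t,t'}(z)e(z\xi)\,dz.
\end{align*}
By Poisson summation in $m$, the sum to be estimated equals
\begin{equation}\label{eq:dual}
\frac1\theta\sum_{r,r'}\xi_r\overline{\xi_{r'}}\sum_{n\in\Z}C_{r,r'}(\overline ln)\,A_{t_r,t_{r'}}\Big(\frac n{q_0\theta}\Big).
\end{equation}

We have $\sum_{1\leq n\leq y}(n,q_0)n^{-1/2}\leq2\tau(q_0)y^{1/2}$ for all $y>0$. By Theorem \ref{thm:correlation} and Lemma \ref{lem:arch}, the terms of \eqref{eq:dual} with $n\neq0$ therefore contribute
\[
\ll\frac{R^2q_0^{1/2+\eps}}\theta\sum_{1\leq n\leq2q_0\theta}(n,q_0)\Big(\frac{q_0\theta}{Un}\Big)^{1/2}\ll\frac{R^2q_0^{3/2+\eps}}{U^{1/2}}.
\]

The terms with $n=0$ add up to
\[
\frac1\theta\sum_{x\in\Omega}\int_\R\Big|\sum_r\xi_r\Phi_r(x)f_{t_r}(y)\Big|^2dy.
\]
The map $x\mapsto1+c\overline x$ embeds the common support of the $\Phi_r$ in the group of units modulo $q_2$ that are congruent to $1$ modulo $c$. This group has order at most $q_0$. Extend the sum to the whole group by positivity, and open the square. Only the pairs for which $\chi_r\overline{\chi_{r'}}$ is a character modulo $g$ survive.

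For fixed $r$, these $\chi_{r'}$ lie in at most $\varphi(g)/\varphi(d)\leq g/d$ cosets of the characters modulo $d$. Within one coset the $t_{r'}$ are $G$-spaced, so $\sum_{r'}|A_{t_r,t_{r'}}(0)|\ll X/G$ by \eqref{eq:ibp}. The total is $O(\theta^{-1}q_0R\,gX/D)$, as required.
\end{proof}

\section{Harmonic analysis steps}\label{sec:harmonic}
We now prove Proposition \ref{prop:main}.

\subsection{Opening the square}
Fix a Schwartz function $\omega\geq0$ with $\omega\geq1$ on $[0,1]$, such that $\Lambda(y)=\int\omega(u)e^{-iuy}\,du$ is supported on $|y|\leq1/10$. Majorize the $r$th interval by $\omega((t-t_r)/G)$. By orthogonality, the $r$th term of the proposition is at most
\[
\varphi(d)G\sum_{n'\equiv n\bmod d}\chi_r(n'+a)\overline{\chi_r}(n+a)\Big(\frac{n'}n\Big)^{-it_r}\frac{W(n'/N)W(n/N)}{\sqrt{n'n}}\Lambda\Big(G\log\frac{n'}n\Big).
\]
The diagonal is $O(D)$. The terms with $n'<n$ are conjugate to those with $n'>n$, so let $n'=n+h$ with $h\geq1$ and $d\mid h$. The supports force $9G\leq n/h\leq2N$.

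Insert the partition of unity $W(n/(hX))$, where $X$ is dyadic and $G\leq X\leq4N$. With $y=n/(hX)$, $\eta=hX/N$ and $\delta=1/X$, the smooth weight becomes $(hX)^{-1}$ times
\[
\frac{W(\eta(y+\delta))W(\eta y)W(y)}{\sqrt{y(y+\delta)}}\Lambda\big(G\log(1+\delta/y)\big).
\]
This function is supported on $y\in[1/2,2]$, $\eta\in[1/4,4]$. Its partial derivatives of each order are bounded, since $G\delta\leq1$. By Mellin inversion in $\eta$, it equals
\[
\int_\R w_u(y)\eta^{iu}\frac{du}{1+u^2},
\]
where $w_u$ is supported on $[1/2,2]$ and $w_u^{(j)}\ll_j1$ uniformly in $u$.

It therefore suffices to prove the bound of the proposition for
\[
\mathcal S=D\sum_{r\leq R}\Big|\sum_{\substack{1\leq h\leq4N/X\\ d\mid h}}\frac{h^{iu}}{hX}\sum_n\chi_r(n+a+h)\overline{\chi_r}(n+a)f_{t_r}\Big(\frac n{hX}\Big)\Big|,
\]
uniformly in $u$ and $X$, with $f_t$ as in \eqref{eq:ft}. After a dyadic division of the indices $r$, we may also assume that $U\leq1+|t_r|/X<2U$ for all $r$, where $1\leq U\leq2T/G$.

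\subsection{Poisson summation}
Summing over $n$ in classes modulo $q$ gives
\begin{equation}\label{eq:Poisson}
\mathcal S=\frac Dq\sum_{r\leq R}\Big|\sum_{\substack{1\leq h\leq4N/X\\ d\mid h}}h^{iu}\sum_{k\in\Z}e_q(-ak)\,\mathcal G_r(h,k)\,\widehat{f_{t_r}}\Big(\frac{Xhk}q\Big)\Big|,
\end{equation}
where
\[
\mathcal G_r(h,k)=\sum_{x\bmod q}\chi_r(x+h)\overline{\chi_r}(x)e_q(kx).
\]

\subsection{The zero frequency}
As $\chi_r$ is primitive, Parseval's identity shows that $\mathcal G_r(h,0)$ is the Ramanujan sum modulo $q$ at $h$. Hence $|\mathcal G_r(h,0)|\leq(h,q)$. By \eqref{eq:ibp}, the terms with $k=0$ contribute
\[
\ll\frac Dq\sum_r\frac{\tau(q)N}X\Big(1+\frac{|t_r|}X\Big)^{-1}\ll q^\eps\sum_r\frac{DN}{q(G+|t_r|)}.
\]

\subsection{The non-zero frequencies}
Fix the value $g=(h,q)$, a multiple of $d$, and adopt the notation of \S\ref{sec:ineq}. Write $h=gh_0$. Then $h_0$ is coprime to $q_0$, and hence to $q_2$. The substitution $x=q_2x_1+q_1h_0x_2$ gives
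\[
\mathcal G_r(h,k)=\Big(\sum_{\substack{x_1\bmod q_1\\(x_1,q_1)=1}}e_{q_1}(kx_1)\Big)\Big(\sum_{x_2\bmod q_2}\Phi_r(x_2)e_{q_2}(h_0kx_2)\Big).
\]
The first factor is $\sum_{l\mid(q_1,k)}l\mu(q_1/l)$, where $\mu$ is now the M\"obius function. Since $\Phi_r$ has period $q_2/c$, the second factor vanishes unless $c\mid k$, and then it equals $cK_r(h_0k/c)$.

Fix also $l\mid q_1$, and note that $(l,q_2)=1$. There are at most $\tau(q)^2$ pairs $(g,l)$. Write $k=clk_0$ and $m=h_0k_0$, and put
\[
\theta=\frac{Xcl}{q_0},\qquad\text{so that}\qquad\frac{Xhk}q=\theta m,\qquad\frac{Dcl}q=\lambda\theta.
\]
The pair $(g,l)$ contributes to \eqref{eq:Poisson} at most
\[
\mathcal S(g,l)=\lambda\theta\sum_{r\leq R}\Big|\sum_{m\neq0}\alpha_mK_r(lm)\widehat{f_{t_r}}(\theta m)\Big|,
\]
where $|\alpha_m|\leq\tau(|m|)$ and $\alpha_m$ does not depend on $r$.

By \eqref{eq:ibp}, the terms with $|m|>Q^\eps U/\theta$ contribute $O(R)$. In the rest, replace the absolute values by factors $\xi_r$ of modulus one, move the sum over $r$ inside, and apply Cauchy's inequality in $m$. Lemma \ref{lem:sieve} gives
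\begin{align*}
\mathcal S(g,l)&\ll R+Q^\eps\lambda\theta\Big(\frac U\theta\Big)^{1/2}\Big(\frac{Rq_0}{\lambda\theta}+\frac{R^2q_0^{3/2}}{U^{1/2}}\Big)^{1/2}\\
&\ll R+Q^\eps\Big((\lambda Rq_0U)^{1/2}+R\lambda(q_0\theta)^{1/2}(q_0U)^{1/4}\Big).
\end{align*}
Finally, $\lambda\leq1$, $q_0U\leq2Q/D$, and $q_0\theta=Xcl\leq Xg=D/\lambda$. Therefore
\[
\mathcal S(g,l)\ll Q^\eps\big((RQ/D)^{1/2}+R(QD)^{1/4}\big).
\]
This proves Proposition \ref{prop:main}, and with it all the results of the introduction. \qed

\end{document}
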